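\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3.2cm]{geometry}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{subsection}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\om}{\omega}
\newcommand{\al}{\alpha}
\newcommand{\si}{\sigma}
\newcommand{\bE}{\mathbf E}
\newcommand{\bW}{\mathbf W}
\newcommand{\Nn}{\mathcal N}
\newcommand{\Dd}{\mathcal D}
\newcommand{\TD}{\widetilde D}
\newcommand{\acc}{\mathrm{acc}}

\title{Staircases in rational symplectic four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A symplectic four-manifold has a staircase if its ellipsoidal capacity function has infinitely many nonsmooth points. The Hirzebruch surfaces with this property have been classified. This paper treats all blowups of the projective plane and all convex toric domains. We prove the conjecture of Cristofaro-Gardiner--Holm--Mandini--Pires that a rational convex toric domain has a staircase only if its polygon is a scaling of a reflexive one. Likewise, among closed rational four-manifolds with rational symplectic class, only the monotone ones with $c_1^2\ge5$ have staircases. With no rationality assumption, we show that the accumulation point of a staircase is irrational, and we give a necessary and sufficient condition for a target of finite type to have an ascending staircase. Finally, the staircase criterion known for Hirzebruch surfaces is shown to fail for a two-fold blowup.
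\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview and statement of main theorem}
Let $E(x,y)\subset\mathbb C^2$ be the ellipsoid $\{\pi|\zeta_1|^2/x+\pi|\zeta_2|^2/y<1\}$. The ellipsoidal capacity function of a symplectic four-manifold $X$ is
\[
c_X(z):=\inf\{\lambda\mid E(1,z)\text{ embeds symplectically in }\lambda X\},\qquad z\ge1 .
\]
We say that $X$ has a {\bf staircase} if $c_X$ has infinitely many nonsmooth points.

We consider two kinds of {\bf target} $X$, each described by a vector $(b_0;b_1,b_2,\dots)$.
\begin{itemize}
\item A closed rational manifold. This is either a blowup of $\CP^2(b_0)$ with weights $b_1,\dots,b_n$, or a product of spheres of areas $k,l$, whose vector is $(k+l;k,l)$.
\item A convex toric domain $X_\Omega$, where $\Omega\subset\R^2_{\ge0}$ is compact and convex with nonempty interior. Its vector is the negative weight expansion of $\Omega$, which may be infinite; see \cite{CG1,CGMM}.
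\end{itemize}
The target has {\bf finite type} if its vector is finite, and has {\bf rational class} if its vector is proportional to an integer vector. Put
\[
P:=3b_0-\sum_{i\ge1}b_i,\qquad V:=b_0^2-\sum_{i\ge1}b_i^2 .
\]
For a toric domain these are the affine perimeter and twice the area of $\Omega$. The volume constraint is $c_X(z)\ge v_X(z):=\sqrt{z/V}$. When $P>0$ and $P^2\ge4V$, define $x_0\ge y_0>0$ and the {\bf accumulation point} by
\[
x_0+y_0=P,\qquad x_0y_0=V,\qquad z_0=\acc(X):=x_0/y_0 .
\]
It is {\bf unobstructed} if $c_X(z_0)=v_X(z_0)$, and {\bf blocked} otherwise. The accumulation theorem \cite[Thm.~1.13, \S1.3]{AADT}, \cite[Thm.~1.2.2]{CGMM} says that if $X$ has a staircase, then $z_0$ is defined and unobstructed, and the nonsmooth points converge to it. The staircase is {\bf ascending} if infinitely many of them lie below $z_0$.

The first staircase was found by McDuff--Schlenk \cite{ball} for the ball. Cristofaro-Gardiner--Holm--Mandini--Pires found staircases for twelve reflexive polygons, and conjectured \cite[Conj.~1.23]{AADT} that a convex toric domain with rational class has a staircase only if $\Omega$ is a scaling of a reflexive polygon. Usher \cite{U} had shown that irrational classes behave quite differently.

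For the Hirzebruch surfaces $H_b$, with vector $(1;b)$, Magill--McDuff--Weiler \cite[Thm.~1.1.1]{MMW} built on \cite{ICERM,MM} to describe the blocked parameters. They showed that all other $b$ have staircases, except perhaps for a sequence of special rational values. Magill--Pires--Weiler \cite{MPW} ruled out staircases at those values. They deduced the conjecture for $H_b$, together with the criterion
\begin{equation}\label{eq:crit}
H_b\text{ has a staircase}\iff \acc(H_b)\text{ is irrational and unobstructed}.
\end{equation}
Magill \cite{Ma} has since recast \eqref{eq:crit} in terms of almost toric fibrations. The conjecture is also known for ellipsoids \cite{CG2} and integral polydisks \cite{CFS}. It was expected in \cite[Rmk.~1.2.2, \S1.3]{MPW} that \eqref{eq:crit} extends to all toric blowups of $\CP^2$. Cristofaro-Gardiner--Magill--McDuff \cite[\S1.4]{CGMM} asked whether the accumulation point of a staircase in a convex toric domain must be irrational.

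Our main result settles these three problems.

\begin{thm}\label{thm:main}
\begin{itemize}
\item[(i)] If a target $X$, of finite type or not, has a staircase, then $\acc(X)$ is irrational.
\item[(ii)] A convex toric domain $X_\Omega$ with rational class has a staircase if and only if, up to scaling and translation, $\Omega$ is a reflexive polygon with at least five boundary lattice points.
\item[(iii)] A closed rational manifold with rational class has a staircase if and only if it is monotone and $c_1^2\ge5$.
\item[(iv)] A target of finite type has an ascending staircase if and only if $z_0=\acc(X)$ is defined, irrational and unobstructed, and $c_X$ is not constant on any interval $[z_0-\delta,z_0]$ with $\delta>0$.
\item[(v)] Let $\si=(3+\sqrt5)/2$. The toric two-fold blowup of $\CP^2$ with vector
\[
(17\si-9;\ 9\si-5,\ 3\si-2)
\]
has an irrational, unobstructed accumulation point, but no staircase.
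\end{itemize}
\end{thm}

The existence of the staircases in (ii) and (iii) is due to \cite[Thm.~1.19]{AADT} and the earlier work cited there. We include a short proof.

\subsection{Further results}
We work in the lattice with orthogonal basis $L,E_1,E_2,\dots,e_1,e_2,\dots$, where $L^2=1$ and $E_i^2=e_j^2=-1$. The $E_i$ correspond to the $b_i$, and the $e_j$ to the ellipsoid. Let $H$ be the integral span of $L$ and the $E_i$, and put $\om:=b_0L-\sum b_iE_i$. Let $c_1$ be the linear function with $c_1(L)=3$ and $c_1(E_i)=c_1(e_j)=1$. Thus $\om^2=V$ and $c_1(\om)=P$. An integral class is {\bf exceptional} if it has $c_1=1$ and is represented by an embedded sphere of square $-1$.

The {\bf weight expansion} $w(x,y)=(w_1,w_2,\dots)$ is defined by $w(x,y)=w(y,x)$ and $w(x,y)=(y,w(x-y,y))$ for $x\ge y$, stopping when an argument is zero. It satisfies $\sum w_j^2=xy$. Also $\sum w_j=x+y-s$ if $(x,y)=s(p,q)$ with $p,q$ coprime integers, and $\sum w_j=x+y$ if $x/y$ is irrational.

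A {\bf perfect class} with {\bf center} $p/q\ge1$ (in lowest terms) is an exceptional class $\bE=A-\sum_j w_j(p,q)e_j$ with $A\in H$. Its obstruction is
\[
\mu_\bE(z):=\frac{\min(p,qz)}{\om\cdot A}.
\]
It is shown in \cite{MMW} that every blocked $H_b$ is blocked by a perfect class. This holds for all targets of finite type, and in a stronger form.

\begin{thm}\label{thm:perfect}
If $X$ has finite type and $z_0$ is defined, then
\[
c_X(z)=\max\Bigl\{v_X(z),\ \sup_{\bE\ \mathrm{perfect}}\mu_\bE(z)\Bigr\},\qquad 1\le z\le z_0 .
\]
\end{thm}

The special rational values of \cite{MMW} are instances of the next result.

\begin{thm}\label{thm:rat}
Suppose that $z_0=p/q$, in lowest terms, is unobstructed. Then $X$ has finite type, and can be scaled so that $\om$ is integral and $(x_0,y_0)=(2p,2q)$. Moreover, $c_X$ is affine on a one-sided neighborhood of $z_0$ on each side.
\end{thm}

\begin{rmk}
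The proof of Theorem~\ref{thm:main}~(iv) shows that, when $z_0$ is irrational and unobstructed, the only thing that can prevent an ascending staircase is a perfect class with center $p/q<z_0$ and $\om\cdot A=py_0$. Hence \eqref{eq:crit} does hold for every target of finite type such that $y_0$ is not a rational linear combination of the $b_i$. One case is left open: when such a perfect class exists, we do not give a criterion for a descending staircase. Both outcomes occur, by \cite{MMW} and Theorem~\ref{thm:main}~(v). \hfill$\Diamond$
\end{rmk}

\subsection{Nature of the proofs}
We make no use of the recursive description of the perfect classes of $H_b$. There are three arguments.

The first is geometric. We realize all the blowups on a nodal anticanonical curve, so that the negative curves of interest are perfect classes. This device is familiar from the work of Dumnicki et al.\ on valuations of the plane \cite{DHKRS}, from the theory of Looijenga pairs \cite{GHK}, and from McDuff--Siegel \cite{MS1,MS2}, who relate perfect classes to unicuspidal curves. See also Evans \cite{Ev} for the link with ellipsoid embeddings.

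The second concerns rational $z_0$. We show that a full filling at $z_0$ forces a blowup of $X$ to be ruled, and find linear obstructions using the ruling and the adjoint class. The lattice counts here are in the spirit of the analysis of $E(3,4)$ in \cite{CG2}.

The third is arithmetic, and concerns rational classes with irrational $z_0$. As observed in \cite[\S6]{AADT}, a staircase then constrains the error term in Hardy and Littlewood's count of lattice points in a triangle. We show that this error is unbounded below unless $P/V$ is an integer. The point is that a nonnegative sequence with finite mean cannot have infinitely many large Fourier coefficients at well separated frequencies.

\section{Description of the obstructions}

\subsection{Admissible classes}
Say that $(x,y)$ {\bf fits} if $E(\lambda x,\lambda y)$ embeds in $X$ for every $\lambda<1$. For $x\ge y$ this means that $y\,c_X(x/y)\le1$. Decreasing $x$ or $y$ preserves this property. So $c_X(z)$ is nondecreasing, $c_X(z)/z$ is nonincreasing, and $c_X$ is locally Lipschitz. Put
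\[
\al_{x,y}:=\om-\sum_jw_j(x,y)e_j,\qquad \chi(G):=1+\tfrac12\bigl(G^2+c_1(G)\bigr).
\]
Integral classes $G$ always have finitely many nonzero coefficients. A real class $\al=(\al_0;\al_1,\al_2,\dots)$, with $\al_0>0$ and $\al_i\ge0$, is {\bf admissible} if $\al\cdot G\ge0$ for every integral $G$ with $G\cdot L\ge0$ and $\chi(G)\ge1$. An infinite vector is admissible exactly when its finite truncations are. We use the following known facts.

\begin{prop}\label{prop:known}
\begin{itemize}
\item[(i)] The pair $(x,y)$ fits if and only if $\al_{x,y}$ is admissible. In particular $\om$ is admissible.
\item[(ii)] A finite vector $\al$ is admissible if and only if $\al^2\ge0$ and $\al\cdot G\ge0$ for all exceptional $G$. In particular, Cremona moves between nonnegative vectors preserve admissibility.
\item[(iii)] The $(k+1)$st smallest of the numbers $ix+jy$ $(i,j\in\Z_{\ge0})$, counted with repetition, is $\max\{\sum m_jw_j(x,y)\mid m_j\in\Z,\ \sum m_j(m_j+1)\le2k\}$.
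\end{itemize}
\end{prop}

The reduction of ellipsoid embeddings to ball packings is in \cite{Mc1,CG1}, \cite[\S1.3]{AADT} and \cite[Thm.~1.2.1]{CGMM}. The packing criteria that give (i) and (ii) are in \cite[Thm.~2, Prop.~6]{Hu}. For (iii) see \cite{Mc2,CCFHR}.

For the rest of this section $X$ has finite type and $P>0$. We identify $c_1|_H$ with the class $3L-\sum E_i$. Define
\[
\Nn_{x,y}(t):=\#\{(i,j)\in\Z_{\ge0}^2\mid ix+jy\le t\},\qquad Q(t):=\frac{t^2+Pt}{2V}.
\]
If $A^\perp$ is the projection of $A\in H$ to the negative definite space $\om^\perp$, then
\begin{equation}\label{eq:chiQ}
\chi(A)-Q(\om\cdot A)=1+\tfrac12\bigl((A^\perp)^2+c_1(A^\perp)\bigr).
\end{equation}
This quantity is bounded above, and is unchanged when a multiple of $\om$ is added to $A$.

\begin{lemma}\label{lem:count}
If $A\in H$ has $A\cdot L<0$ and $\om\cdot A>-P$, then $\chi(A)\le0$. The pair $(x,y)$ fits if and only if
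\begin{equation}\label{eq:count}
\chi(A)\le\Nn_{x,y}(\om\cdot A)\qquad\text{for all }A\in H\text{ with }\om\cdot A>-P .
\end{equation}
When $-P<\om\cdot A\le0$, this inequality holds for every $(x,y)$.
\end{lemma}

\begin{proof}
If $A=(d;m_1,\dots,m_n)$ then $2\chi(A)=(d+1)(d+2)-\sum m_i(m_i+1)$, which is $\le0$ for $d=-1,-2$. If $d\le-3$, then $A'=-c_1-A$ has $A'\cdot L\ge0$ and $\om\cdot A'<0$. Thus $\chi(A)=\chi(A')\le0$, since $\om$ is admissible.

By Proposition~\ref{prop:known} (i) and (iii), $(x,y)$ fits exactly when $\chi(A)\le\Nn_{x,y}(\om\cdot A)$ for all $A$ with $A\cdot L\ge0$. Such an $A$ has $\chi(A)\le0$ if $\om\cdot A<0$. With the first claim, this gives the second. The last claim holds because some pair fits, and $\Nn_{x,y}(t)$ is independent of $(x,y)$ for $t\le0$.
\end{proof}

\begin{lemma}\label{lem:degree}
Let $xy\le V-\epsilon$ with $\epsilon>0$. Suppose $A\in H$ has $A^2\ge-1$ and $0\le\om\cdot A\le\sqrt{(A^2+1)xy}$. Then $\om\cdot A\le V/\sqrt\epsilon$, and $A$ lies in a finite set depending only on $X$ and $\epsilon$.
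\end{lemma}

\begin{proof}
Put $t=\om\cdot A$. Since $A^2\le t^2/V$, we get $t^2(V-xy)\le Vxy\le V^2$. Moreover $-(A^\perp)^2\le t^2/V+1$, so $A$ is bounded.
\end{proof}

\subsection{The anticanonical cycle}\label{ss:cycle}
Let $S$ be the blowup of $\CP^2$ at $n$ smooth points of an irreducible nodal cubic, so that $H_2(S)=H$. Let $D$ be the proper transform of the cubic. We choose the points so that no curve in $S$ is disjoint from $D$. Very general points have this property. Indeed, the class of such a curve would restrict trivially to $\mathrm{Pic}^0(D)\cong\mathbb C^*$, and for each nonzero class this is a proper condition on the points.

Fix coprime $p\ge q$. Starting from $(1,0)$ and $(0,1)$, repeatedly insert the sum of the two vectors adjacent to the direction $(p,q)$. This produces vectors
\[
(p_1,q_1)=(1,1),\ \dots,\ (p_\ell,q_\ell)=(p,q),\qquad p_k\ge q_k .
\]
Perform the corresponding toric blowups at the node of $D$, to obtain a surface $Y=Y_{p,q}$. Let $e_k$ and $D_k$ be the total and proper transforms of the $k$th exceptional curve, and let $\TD$ be the proper transform of $D$. The $D_k$, ordered by $p_k/q_k$, form a chain whose ends are joined by $\TD$. The resulting cycle $\Dd$ is anticanonical.

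Put $\bW_k:=\sum_jw_j(p_k,q_k)e_j$. Induction along the Euclidean algorithm gives the standard identities
\begin{equation}\label{eq:W}
\bW_k\cdot D_j=-\delta_{jk},\qquad \bW_k\cdot\TD=p_k+q_k,\qquad \bW_j\cdot\bW_k=-\min(p_jq_k,p_kq_j).
\end{equation}

Call an irreducible curve $C\subset Y$ {\bf internal} if $C\not\subset\Dd$ and $C^2<0$. Our choice of points gives $c_1(C)=\Dd\cdot C\ge1$. By adjunction, $C$ is then a smooth rational curve with $C^2=-1$ and $\Dd\cdot C=1$. The $D_k$ have the same span as the $e_k$. So by \eqref{eq:W} there are two possibilities: either $C$ meets $\TD$ and its class lies in $H$, or $C$ meets some $D_k$ and its class is a perfect class $A-\bW_k$ with center $p_k/q_k$.

\begin{prop}\label{prop:nef}
Let $(x,y)=s(p,q)$ satisfy $x+y\le P$ and $xy\le V$. The following are equivalent:
\begin{itemize}
\item[(a)] $(x,y)$ fits;
\item[(b)] $\min(p'y,q'x)\le\om\cdot A$ for every perfect class $A-\sum w_j(p',q')e_j$;
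\item[(c)] $\al_{x,y}$ is nef on $Y_{p,q}$.
\end{itemize}
The implication {\rm (a)$\Rightarrow$(b)} holds for arbitrary $x,y>0$.
\end{prop}

\begin{proof}
Assume (a), and let $s'=\min(x/p',y/q')$. Then $s'(p',q')$ fits. Pairing the corresponding admissible class with the perfect class gives $s'p'q'\le\om\cdot A$, which is (b).

Assume (b), and write $\al=\al_{x,y}=\om-s\bW_\ell$. By \eqref{eq:W}, $\al\cdot D_k\ge0$ for all $k$, and $\al\cdot\TD=P-x-y\ge0$. An internal curve with class in $H$ pairs nonnegatively with $\al$ because $\om$ is admissible. An internal curve with class $A-\bW_k$ gives $\om\cdot A-\min(p_ky,q_kx)\ge0$. Every other irreducible curve lies in the closed forward light cone, and so does $\al$. This proves (c).

Assume (c). An integral class $G$ on $Y$ with $G\cdot L\ge0$ and $\chi(G)\ge1$ is effective by Riemann--Roch, so $\al\cdot G\ge0$. Hence $\al$ is admissible, and (a) holds.
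\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:perfect}]
Let $f(z)$ be the right hand side. Then $c_X\ge f$ by (a)$\Rightarrow$(b). For rational $z\le z_0$ put $(x,y)=(z,1)/f(z)$. Then $xy\le V$, and
\[
(x+y)^2=xy\,\frac{(1+z)^2}{z}\le V\,\frac{(1+z_0)^2}{z_0}=P^2 .
\]
Since (b) holds, $(x,y)$ fits, and so $c_X(z)\le f(z)$. Finally, $f$ is continuous because $f(z)$ is nondecreasing and $f(z)/z$ is nonincreasing. So the equality extends to irrational $z$.
\end{proof}

\section{Rational accumulation points}

\subsection{Isotropic classes}
The next lemma refines the perimeter obstruction to full fillings found in \cite{CGMM}. It allows infinite vectors.

\begin{lemma}\label{lem:iso}
Let $\al$ be admissible, with $\sum\al_i<\infty$, $\al^2=0$ and $s:=c_1(\al)>0$. Then $\al=\frac s2F$ for an integral class $F$. In particular $\al$ has finitely many nonzero entries.
\end{lemma}

\begin{proof}
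Suppose that some integral $B$ has $\eta:=\al\cdot B\in(0,s/2)$. For large real $\lambda$, round the entries of $\lambda\al$ down to integers. The pairing of the result with $\al$ is bounded independently of $\lambda$. So by adding a bounded multiple of $B$ we obtain an integral class $G=\lambda\al+\xi$ with
\[
-\eta\le\al\cdot G=\al\cdot\xi<0 .
\]
The entries of $\xi$ are bounded, and $\sum|\xi_i|\le O(1)+\sum\min(1,\lambda\al_i)=o(\lambda)$. Therefore
\[
G^2+c_1(G)=2\lambda\,\al\cdot\xi+\lambda s+o(\lambda)\ge\lambda(s-2\eta)+o(\lambda)>0 .
\]
Since $G\cdot L>0$, this contradicts admissibility.

Thus the pairings of $\al$ with integral classes form a group $\eta_0\Z$ with $\eta_0\ge s/2$. The class $F=\al/\eta_0$ has integer entries and $0<c_1(F)\le2$. As $c_1(F)\equiv F^2=0$ modulo $2$, we get $c_1(F)=2$.
\end{proof}

Now assume that $z_0=p/q$ is unobstructed, and write $(x_0,y_0)=s(p,q)$. The class $\al_{x_0,y_0}$ is admissible, has square zero, and has $c_1=s>0$. By Lemma~\ref{lem:iso}, $X$ has finite type, and after scaling
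\begin{equation}\label{eq:norm}
\om\in H,\quad (x_0,y_0)=(2p,2q),\quad V=4pq,\quad P=2p+2q .
\end{equation}
Moreover $F:=\al_{x_0,y_0}=\om-2\bW_\ell$ has $F^2=0$ and $c_1(F)=2$. We keep these assumptions for the rest of this section.

\subsection{The capacity function near $z_0$}
Say that $c_X$ is {\bf steep} on one side of $z_0$ if there is $\kappa>0$ with $c_X(z)\ge v_X(z)+\kappa|z-z_0|$ for all $z$ near $z_0$ on that side. Suppose that every pair $(x,y)$ that fits, is close to $(x_0,y_0)$, and has $x/y$ on the given side, satisfies
\begin{equation}\label{eq:line}
ix+jy\le ix_0+jy_0
\end{equation}
for fixed $i,j\ge0$. Then $c_X(z)\ge(iz+j)/(ix_0+jy_0)$ there. Comparing slopes at $z_0$, we see that \eqref{eq:line} makes $c_X$ steep on the left if $iz_0<j$, and steep on the right if $iz_0>j$.

\begin{lemma}\label{lem:steep}
If $c_X$ is steep on one side of $z_0$, then it is affine near $z_0$ on that side.
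\end{lemma}

\begin{proof}
Let $z$ be a rational point on that side, with $\theta:=|z-z_0|$ small, and put $(x,y)=(z,1)/c_X(z)$. We write $c,C$ for positive constants independent of $z$. Then $(x,y)$ fits, and
\[
|x-x_0|+|y-y_0|\le C\theta,\qquad V-xy\ge c\theta .
\]
For small $\epsilon>0$ the pair $(1+\epsilon)(x,y)$ does not fit, so it is obstructed by an exceptional class $G=A-\sum m_je_j$. Here $\sum m_j^2=A^2+1$. By Cauchy--Schwarz and Lemma~\ref{lem:degree}, only finitely many $G$ can occur. Letting $\epsilon\to0$, we find one with
\[
0<t:=\om\cdot A=\sum m_jw_j(x,y)\le C\theta^{-1/2}.
\]
Note that $t$ is an integer. Since $\sum m_j(m_j+1)=2\chi(A)-2$, Proposition~\ref{prop:known}~(iii) shows that the $\chi(A)$th smallest of the numbers $ix+jy$ is at least $t$. By \eqref{eq:count} it is at most $t$. So $i_0x+j_0y=t$ for some $(i_0,j_0)$, and by \eqref{eq:chiQ}
\begin{equation}\label{eq:upper}
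\#\{(i,j)\in\Z_{\ge0}^2\mid ix+jy<t\}<\chi(A)\le Q(t)+C .
\end{equation}

We next bound this count from below. For the lattice points in question, the linear function $\phi(i,j):=i(x-x_0)+j(y-y_0)$ has $|\phi|\le Ct\theta<1$. Hence $i_0x_0+j_0y_0=t$, so that $t$ is even. Further, the count in \eqref{eq:upper} includes all points with $ix_0+jy_0<t$, and all points on the segment $ix_0+jy_0=t$ at which $\phi<0$.

Because $p,q$ are coprime, there are $Q(t)-t/V+O(1)$ points of the first kind, and the segment carries $2t/V+O(1)$ evenly spaced lattice points. At the midpoint of the segment,
\[
\phi=\frac t{2V}\bigl(xy-V-(x-x_0)(y-y_0)\bigr)\le-ct\theta .
\]
Since $|\phi|\le Ct\theta$, it follows that $\phi<0$ on a fraction at least $\frac12+c$ of the segment. The count in \eqref{eq:upper} is therefore at least $Q(t)+ct-C$, and we conclude that $t\le C$.

Thus $c_X(z)=(i_0z+j_0)/t$, where $(i_0,j_0,t)$ lies in a fixed finite set. By continuity, the graph of $c_X$ near $z_0$ on this side lies in a finite union of lines. Hence it lies in one of them, once we are close enough to $z_0$.
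\end{proof}

\begin{lemma}\label{lem:left}
If $p>q$, then $c_X$ is steep on the left.
\end{lemma}

\begin{proof}
The class $A=\om-c_1$ has $\om\cdot A=4pq-2p-2q=:t>0$ and $\chi(A)=2pq-p-q+1$. The points counted by $\Nn_{x_0,y_0}(t)$ are those with $p(i+1)+q(j+1)\le2pq$. They lie in the rectangle $[0,2q-2]\times[0,2p-2]$, and the only one giving equality is its center $(q-1,p-1)$. By central symmetry their number is
\[
\tfrac12\bigl((2p-1)(2q-1)+1\bigr)=\chi(A).
\]
For $(x,y)$ near $(x_0,y_0)$, no other point is counted by $\Nn_{x,y}(t)$. So if $(x,y)$ fits, \eqref{eq:count} forces $(q-1,p-1)$ to be counted. This is \eqref{eq:line} with $(i,j)=(q-1,p-1)$, and $(q-1)p/q<p-1$.
\end{proof}

\begin{lemma}\label{lem:right}
If $q\ge2$, then $c_X$ is steep on the right.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:nef}, $F$ is nef on $Y=Y_{p,q}$. Since $F^2=0$ and $c_1(F)=2$, it is the fiber class of a ruling $Y\to\CP^1$. By \eqref{eq:W}, $F\cdot D_\ell=2$ and $F$ vanishes on the other components of $\Dd$. These form a chain, which must lie in a single fiber $F_0$.

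As $q\ge2$, the ends of this chain are two of the curves $D_k$. Call them $D_-$ and $D_+$, where $p_-/q_-<p/q<p_+/q_+$, so that $qp_+-pq_+=1$. Both meet $D_\ell$. Hence both have multiplicity one in $F_0$, and no other component of $F_0$ meets $D_\ell$. The components of $F_0$ outside the chain are internal curves.

Suppose one of these has class $A-\bW_k$ with $p_k/q_k>p/q$. Since it pairs to zero with $F$, we have $\om\cdot A=q_kx_0$. Then Proposition~\ref{prop:nef}~(b) gives \eqref{eq:line} with $(i,j)=(q_k,0)$, and we are done. So assume that each internal component $C$ of $F_0$ meets either $\TD$ or some $D_k$ with $p_k/q_k<p/q$. Put $p_C=0$ in the first case and $p_C=p_k$ in the second.

If $x/y$ is slightly larger than $p/q$, write $(x,y)=s(p,q)+r(p_+,q_+)$, where $s>0$ and $r=qx-py>0$. The truncation of $\al_{x,y}$ to $H_2(Y)$ is $\beta=\om-s\bW_\ell-r\bW_+$. Put $\xi=x_0-x$ and $\eta=y_0-y$. Using \eqref{eq:W} and $F\cdot C=0$, we find
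\[
\beta\cdot\TD=\xi+\eta,\qquad\beta\cdot D_+=p\eta-q\xi,\qquad\beta\cdot C=p_C\eta,\qquad\beta\cdot F=2p\eta,
\]
while $\beta$ vanishes on the remaining components of $F_0$. Let $m$ and $n_C$ be the multiplicities of $\TD$ and $C$ in $F_0$. Comparing the coefficients of $\xi$ and $\eta$ in $\beta\cdot F_0=\beta\cdot F$ gives
\[
m=q,\qquad\sum_Cn_Cp_C=p-q>0 .
\]

Now contract $F_0$ to a smooth fiber, one $(-1)$-curve at a time. Because $m\ge2$, the curve $\TD$ is contracted at some stage. Just before that stage the fiber has the form $q\TD+R$, where $R$ does not contain $\TD$. Let $G$ and $R^*$ be the total transforms in $Y$ of this $(-1)$-curve and of $R$. Then $F_0=qG+R^*$. The effective class $G$ has $\chi(G)=1$ and contains $\TD$ once. It does not contain $D_+$, which has multiplicity one in $F_0$.

We claim that $R^*$ contains each $C$ with $p_C>0$. If not, $C$ lies over a point of $\TD\setminus R$. Every component of $F_0$ that is joined to $C$ by a chain avoiding $\TD$ then lies over the same point, and so has multiplicity divisible by $q$. But $D_-$ is such a component and has multiplicity one. This proves the claim.

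Hence the multiplicities $g_C$ of the curves $C$ in $G$ satisfy $\sum g_Cp_C<(p-q)/q$. Therefore $\beta\cdot G=\xi+j\eta$, where $j=1+\sum g_Cp_C<p/q$. If $(x,y)$ fits then $\beta\cdot G\ge0$. This is \eqref{eq:line} with $i=1$ and $j<z_0$.
\end{proof}

In the remaining case $c_X$ is not steep, and we compute it directly.

\begin{lemma}\label{lem:tangent}
If $q=1$, then $c_X(z)=(z+p)/4p$ for $p\le z\le p+1$.
\end{lemma}

\begin{proof}
For $p\le x/y\le p+1$, the class $G=F-e_{p+1}$ has $\chi(G)=1$ and $\al_{x,y}\cdot G=4p-x-py$. This gives the lower bound. For the upper bound, we show that $(x,y)$ fits whenever $x+py=4p$ and $0<y\le2$.

Let $A\in H$ have $t=\om\cdot A\ge0$, and write $t=2pk+r$ with integers $k\ge0$ and $0\le r<2p$. For each $i\ge0$, at least $\lfloor(t-ix)/y\rfloor+1$ points with first coordinate $i$ are counted by $\Nn_{x,y}(t)$. Also
\[
\frac{t-ix}y+\frac{t-(k-i)x}y=pk+\frac{2r}y\ge pk+r .
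\]
Pairing $i$ with $k-i$ for $0\le i\le k$, and using $\lfloor u\rfloor+\lfloor u'\rfloor\ge\lfloor u+u'\rfloor-1$, we obtain
\[
\Nn_{x,y}(t)\ge M:=\tfrac12(k+1)(pk+r+1).
\]
So it suffices to show that $\chi(A)\le\lceil M\rceil$.

Let $l=\lceil k/2\rceil$ and $B=A-l\om$. By \eqref{eq:norm},
\[
\chi(A)=\chi(B)+l\,\om\cdot B+2pl^2+(p+1)l .
\]
If $k=2l-1$, then $\om\cdot B=r-2p\in(-P,0)$. Hence $\chi(B)\le0$ by Lemma~\ref{lem:count}, and $\chi(A)\le M$. If $k=2l$, then $\om\cdot B=r$. Since $(2p,2)$ fits,
\[
\chi(B)\le\Nn_{2p,2}(r)=\lfloor r/2\rfloor+1=\lceil(r+1)/2\rceil ,
\]
which gives $\chi(A)\le\lceil M\rceil$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rat}]
The first claims are \eqref{eq:norm}. On the left of $z_0$, if $z_0>1$, apply Lemmas~\ref{lem:left} and~\ref{lem:steep}. On the right, apply Lemmas~\ref{lem:right} and~\ref{lem:steep} if $q\ge2$, and Lemma~\ref{lem:tangent} if $q=1$.
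\end{proof}

\section{Proof of main theorem}

\subsection{Lattice points in an irrational triangle}
Part (i) of the next result is essentially contained in Cristofaro-Gardiner--Li--Stanley \cite{CLS}. Part (ii) is the arithmetic input that Theorem~\ref{thm:main} requires.

\begin{prop}\label{prop:lattice}
Let $x>y>0$ be irrational numbers such that $P=x+y$ and $V=xy$ are integers. For $t\in\Z$ put $\Delta(t):=\Nn_{x,y}(t)-Q(t)$.
\begin{itemize}
\item[(i)] If $V\mid P$, then $\Delta(t)=\Delta(t-P)$ for all $t\ge1$.
\item[(ii)] If $V\nmid P$, then $\Delta$ is not bounded below on the positive integers.
\end{itemize}
\end{prop}

\begin{proof}
Let $\psi(u)=u-\lfloor u\rfloor-\frac12$ and $\mathbf e(u)=\exp(2\pi\sqrt{-1}\,u)$. Translation by $(1,1)$ identifies the points counted by $\Nn_{x,y}(t-P)$ with those counted by $\Nn_{x,y}(t)$ that lie off the axes. Also $Q(t)-Q(t-P)=tP/V=t/x+t/y$. Hence, for $t\ge1$,
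\begin{equation}\label{eq:cocycle}
\Delta(t)-\Delta(t-P)=g(t):=-\psi(t/x)-\psi(t/y).
\end{equation}
If $P/V=1/x+1/y$ is an integer then $g=0$, which proves (i).

For (ii), suppose that $V\nmid P$ and that $h:=\Delta+C_0$ is nonnegative on the integers $t>-P$, for some constant $C_0$. We use the logarithmic means
\[
M_T(f):=\frac1{\log T}\sum_{t=1}^T\frac{f(t)}t .
\]

\smallskip\noindent
{\bf Step 1:} {\it $h(t)=O(\log t)$, and there is $M>0$ with $\limsup_T M_T(h)\le M$.}

Let $s>0$ be irrational and $K=\lfloor T/s\rfloor$. Counting the lattice points of $[1,T]\times[1,K]$ on each side of the line $t=ks$ gives $\sum_{t\le T}\lfloor t/s\rfloor+\sum_{k\le K}\lfloor ks\rfloor=TK$. Equivalently,
\[
\sum_{t=1}^T\psi(t/s)+\sum_{k=1}^K\psi(ks)=\frac{(T-sK)^2+(1-s)(T-sK)}{2s}=O(1).
\]
Put $\Psi(u):=\sum_{1\le k\le u}\psi(kx)$. Since $x+y$ is an integer, $\psi(ky)=-\psi(kx)$. Summing \eqref{eq:cocycle} and taking $s=x,y$ therefore gives
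\[
\sum_{j=0}^{P-1}h(T-j)=\Psi(T/x)-\Psi(T/y)+O(1).
\]
As $h\ge0$, we get $h(\lfloor u\rfloor)\le\Psi(u/x)-\Psi(u/y)+O(1)$ for real $u\ge1$.

The quadratic irrational $x$ has bounded partial quotients, so $\Psi(u)=O(\log u)$ as $u\to\infty$; see \cite[Ch.~2, Thms.~3.4, 5.1]{KN}. This proves the first claim. The second follows from
\[
\int_1^Th(\lfloor u\rfloor)\frac{du}u\le\int_{1/x}^{1/y}\Psi(u)\frac{du}u-\int_{T/x}^{T/y}\Psi(u)\frac{du}u+O(\log T)=O(\log T).
\]

\smallskip\noindent
{\bf Step 2:} {\it Let $\vartheta=P/x$. For each integer $n\ne0$ the limit $\hat h(n):=\lim_TM_T\bigl(h(t)\mathbf e(-nt/x)\bigr)$ exists. It is zero if $V\mid nP$, and otherwise}
\begin{equation}\label{eq:hat}
|\hat h(n)|=\frac1{4\pi|n\sin(\pi n\vartheta)|}.
\end{equation}

Let $\psi_n=\int_0^1\psi(u)\mathbf e(-nu)\,du$, so that $|\psi_n|=1/(2\pi|n|)$ and $\psi_{-n}=-\psi_n$. The sequence $t/x$ is equidistributed modulo $1$ along each residue class $t\equiv r$ modulo $V$. On that class $\psi(t/y)=\psi(rP/V-t/x)$. So the mean of $g(t)\mathbf e(-nt/x)$ along it is $-\psi_n+\mathbf e(-nrP/V)\psi_n$. Averaging over $r$, we see that the analogous limit $\hat g(n)$ is $0$ if $V\mid nP$, and is $-\psi_n$ otherwise.

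Because $h(t)=O(\log t)$, a shift of $t$ by $P$ changes the logarithmic means by $o(1)$. Thus \eqref{eq:cocycle} shows that $\hat h(n)$ exists and satisfies $(1-\mathbf e(-n\vartheta))\hat h(n)=\hat g(n)$, as required.

\smallskip\noindent
{\bf Step 3:} {\it Conclusion.}

Consecutive denominators of the convergents of $\vartheta$ are coprime. Since $V\nmid P$, infinitely many of these denominators $n$ have $V\nmid nP$. For them, $n\vartheta$ is within $1/n$ of an integer, and so \eqref{eq:hat} gives $|\hat h(n)|\ge\gamma:=1/(4\pi^2)$.

If $n'\ne0$ is fixed and $n\to\infty$ through these denominators, then $|\sin(\pi(n-n')\vartheta)|$ tends to $|\sin(\pi n'\vartheta)|>0$. Hence $\hat h(n-n')\to0$. We may therefore choose $n_1<n_2<\cdots$ with
\[
|\hat h(n_k)|\ge\gamma,\qquad|\hat h(n_k-n_j)|\le2^{-k}\quad(j<k).
\]
Choose complex numbers $\zeta_k$ of modulus one with $\zeta_k\hat h(n_k)>0$. Put $\phi(t)=\sum_{k=1}^J\zeta_k\mathbf e(-n_kt/x)$ and $\lambda=M/\gamma$. Expanding the square, and using $\sum_{j<k}2^{-k}\le1$, we get
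\[
0\le\limsup_TM_T\bigl(h\,|\lambda-\phi|^2\bigr)\le M(\lambda^2+J)-2\lambda\gamma J+2=M\lambda^2-MJ+2 .
\]
This is false for large $J$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of part (i)]
If $X$ has a staircase, then $z_0$ is unobstructed and is a limit of nonsmooth points. By Theorem~\ref{thm:rat} it cannot be rational.
\end{proof}

\begin{proof}[Proof of part (iv)]
The conditions are necessary by the accumulation theorem and part (i). Conversely, let $z_0$ be irrational and unobstructed, and suppose that $c_X$ is smooth on an interval $I=(z_0-\delta,z_0)$. We show that $c_X$ is constant just below $z_0$, and is given there by a perfect class.

Pick an irrational $z_1\in I$. We first check that $c_X(z_1)>v_X(z_1)$, as is known for toric domains from \cite{CGMM}. If not, the pair $(x,y)$ with $x/y=z_1$ and $xy=V$ fits. Then $\al_{x,y}$ has square zero, has $c_1=P-x-y>0$, and has infinitely many nonzero entries. This contradicts Lemma~\ref{lem:iso}.

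Let $z_2\le z_0$ be the first point after $z_1$ at which $c_X=v_X$. A perfect class has $A^2+1=pq$, and $\min(py,qx)\le\sqrt{pq\,xy}$. So Theorem~\ref{thm:perfect} and Lemma~\ref{lem:degree} show that, locally on $[z_1,z_2)$, $c_X$ is the maximum of finitely many functions $\mu_\bE$. Being smooth, it is either constant or proportional to $z$ on this interval. It meets $v_X$ at $z_2$ from above, so it is constant.

If $z_2<z_0$, then $c_X$ is not differentiable at $z_2$, because $c_X\ge v_X$ and $v_X'>0$. Hence $z_2=z_0$, and $c_X=1/y_0$ on $[z_1,z_0]$. Some $\mu_\bE$ equals this constant on a subinterval. That class has center $p/q<z_0$ and $\om\cdot A=py_0$.
\end{proof}

\begin{proof}[Proof of parts (ii) and (iii)]
We first show that a target with rational class has a staircase if and only if it can be scaled so that
\begin{equation}\label{eq:refl}
\om\in H\quad\text{and}\quad P=V\ge5 .
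\end{equation}

Suppose that $X$ has a staircase, and scale so that $\om$ is a primitive element of $H$. By part (i), $z_0$ is irrational, and hence so are $x_0$ and $y_0$. Moreover $(x_0,y_0)$ fits. Since $H$ is unimodular, we may choose $B_r\in H$ with $\om\cdot B_r=r$ for $0\le r<V$. Apply \eqref{eq:count} and \eqref{eq:chiQ} to $A=B_r+l\om$, where $l\ge0$. This gives
\[
\Nn_{x_0,y_0}(t)-Q(t)\ge\chi(B_r)-Q(r),\qquad t=r+lV .
\]
The left side is thus bounded below on the positive integers, and Proposition~\ref{prop:lattice}~(ii) shows that $V\mid P$. Multiplying $\om$ by the integer $P/V$ makes $P=V$. Since $z_0>1$ we have $P^2>4V$, so \eqref{eq:refl} holds.

Conversely, assume \eqref{eq:refl}. Then $V^2-4V$ is not a square, so $x_0,y_0,z_0$ are irrational. Let $A\in H$ have $\om\cdot A\ge1$. By Proposition~\ref{prop:lattice}~(i) and \eqref{eq:chiQ}, the quantity $\Nn_{x_0,y_0}(\om\cdot A)-\chi(A)$ is unchanged when $A$ is replaced by $A-\om$. After repeating this we have $-P<\om\cdot A\le0$, where the quantity is nonnegative by Lemma~\ref{lem:count}. Hence $z_0$ is unobstructed. No perfect class has $\om\cdot A=py_0$, because $y_0$ is irrational. So the proof of part (iv) shows that $X$ has an ascending staircase.

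It remains to interpret \eqref{eq:refl}. The negative weight expansion of $\Omega$ is integral exactly when $\Omega$ is a translate of a lattice polygon. Such a polygon has $P$ boundary lattice points and, by Pick's theorem, $1+(V-P)/2$ interior ones. So it is reflexive exactly when $P=V$. This proves (ii).

A monotone closed manifold with $c_1^2\ge5$ satisfies \eqref{eq:refl} after scaling. Conversely, let $X$ be closed and satisfy \eqref{eq:refl}. If $X$ is a product of spheres, their areas are positive integers with $k+l=kl$, so $k=l=2$. If $X$ is a blowup of $\CP^2$, put $G=\om-c_1$. Then $\om\cdot G=0$ and $\chi(G)=1$, so $G\cdot L\ge0$ by Lemma~\ref{lem:count}. Every class near $\om$ is also the vector of a blowup, hence is admissible and pairs nonnegatively with $G$. This forces $G=0$. In both cases $X$ is monotone with $c_1^2=V\ge5$, which proves (iii).
\end{proof}

\begin{proof}[Proof of part (v)]
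Using $\si^2=3\si-1$ we find $P=39\si-20$ and $V=393\si-147$. Therefore
\[
x_0=33\si-17,\qquad y_0=6\si-3,
\]
and $z_0\approx5.46$ is irrational. Since $x_0=5y_0+(3\si-2)$ and $y_0=2(3\si-2)+1$,
\[
w(x_0,y_0)=\bigl((6\si-3)^{\times5},(3\si-2)^{\times2},\mathbf w\bigr),\qquad\mathbf w:=w(3\si-2,1).
\]
A Cremona move adds $\al_0-\al_1-\al_2-\al_3$ to each of $\al_0,\dots,\al_3$. Applying six moves to $\al_{x_0,y_0}$, reordering and deleting zeros after each, gives
\begin{align*}
&\bigl(17\si-9;\ 9\si-5,(6\si-3)^{\times5},(3\si-2)^{\times3},\mathbf w\bigr)\\
&\to\bigl(13\si-7;\ (6\si-3)^{\times3},5\si-3,(3\si-2)^{\times3},(2\si-1)^{\times2},\mathbf w\bigr)\\
&\to\bigl(8\si-5;\ 5\si-3,(3\si-2)^{\times3},(2\si-1)^{\times2},(\si-1)^{\times3},\mathbf w\bigr)\\
&\to\bigl(5\si-3;\ 3\si-2,(2\si-1)^{\times3},(\si-1)^{\times3},\mathbf w\bigr)\\
&\to\bigl(3\si-2;\ 2\si-1,(\si-1)^{\times4},\mathbf w\bigr)\\
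&\to\bigl(2\si-1;\ \si,(\si-1)^{\times2},\mathbf w\bigr)\ \to\ (\si;\ 1,\mathbf w)=\bigl(\si;\ w(\si^2,1)\bigr).
\end{align*}
The last vector is admissible, because $c_{\CP^2(1)}(\si^2)=\si$ by \cite{ball}. Hence $z_0$ is unobstructed.

The classes
\[
3L-2E_1-E_2-e_1-\dots-e_5,\qquad 3L-2E_1-e_1-\dots-e_6
\]
are perfect, with centers $5$ and $6$. For them $\om\cdot A$ equals $30\si-15=5y_0$ and $33\si-17=x_0$ respectively. Thus $c_X(z)\ge\max(1/y_0,z/x_0)$ on $[5,6]$. The reverse inequality holds because $(x_0,y_0)$ fits. So $z_0$ is the only nonsmooth point in $(5,6)$, and by the accumulation theorem there is no staircase.
\end{proof}

\end{document}
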